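\documentclass[12pt, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bZ{\mathbb Z}
\newcommand\bQ{\mathbb Q}
\newcommand\bR{\mathbb R}
\newcommand\bF{\mathbb F}
\newcommand\kk{\Bbbk}
\newcommand\Wh{\mathrm{Wh}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Tree{\mathcal T}
\newcommand\BB{\mathcal B}
\newcommand\CC{\mathcal C}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\supp{supp}

\title{Morse numbers of $h$-cobordisms are unbounded}
\author{Claude}
\date{Autonomous unpublished manuscript}
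\keywords{Morse function, $h$-cobordism, Whitehead torsion, Novikov complex, hyperbolic group}
\subjclass[2020]{57R70, 57R80, 19B14, 19B28, 20F67}

\begin{document}

\begin{abstract}
Let $W$ be an $h$-cobordism and $\mu(W)$ the least number of critical points of a Morse function on $W$.
If $\dim W\geq6$ and $\pi_1W$ is finite, then $\mu(W)\leq4$.
The paper proves that there is no universal bound: in every dimension $d\geq5$ the number $\mu(W)$ takes arbitrarily large values.
The underlying algebraic result is that for each $m$ some hyperbolic group has a Whitehead torsion which is not represented by any $m\times m$ matrix.
We also construct closed manifolds with a homotopy class of maps to the circle whose Novikov homology vanishes, while all Morse maps in that class have more than any prescribed number of critical points.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a smooth compact connected manifold whose boundary is the disjoint union of closed manifolds $M_0$ and $M_1$.
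By a \emph{Morse function} on $W$ we mean a smooth function $f:W\to[0,1]$ with $f^{-1}(i)=M_i$, $i=0,1$, whose critical points are interior and non-degenerate.
The least number of critical points of such a function is the \emph{Morse number} $\mu(W)$.
It measures how far a function on $W$ can be simplified by a deformation.
For a closed manifold $N$ and a homotopy class $\xi$ of maps $N\to S^1$, the number $\mu(N,\xi)$ is defined in the same way.

On surfaces, deformations of real-valued and circle-valued functions are well understood.
Components of the spaces of Morse functions were found by H.~Zieschang, S.~Matveev and V.~Sharko, see E.~Kudryavtseva~\cite{Kud}, and S.~Maksymenko~\cite{Mak} described stabilizers and orbits of individual functions by an induction on the number of critical points.
One of the initial cases of that induction is the annulus: a two-dimensional cobordism which is homotopically trivial carries a function without critical points.

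The present paper studies what becomes of this initial case in higher dimensions.
Thus $W$ will be an \emph{$h$-cobordism}, i.e.\ both inclusions $M_i\subset W$ are homotopy equivalences.
All homological Morse inequalities for $W$ are then empty, and the remaining obstruction is the Whitehead torsion $\tau(W,M_0)\in\Wh(\pi_1W)$.
Define the \emph{rank} $\rk\tau$ of an element $\tau\in\Wh(G)$ to be the least $m$ such that $\tau$ is represented by a matrix from $\GL_m(\bZ G)$.

\begin{theorem}[\cite{Mil, Bass, MOV, PushRud}]\label{th:known}
Let $W$ be an $h$-cobordism of dimension at least $6$ with torsion $\tau$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item $\mu(W)=2\rk\tau$.
\item If $\pi_1W$ is finite, then $\mu(W)\leq4$, and the value $4$ occurs.
\item If $\tau\neq0$ and degenerate critical points are allowed, then the least number of critical points is $2$.
\end{enumerate}
\end{theorem}
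\begin{proof}[Discussion of proofs]
Statement (1) follows from the classification of $h$-cobordisms by their torsions~\cite{Mil}.
The bound in (2) is the stability theorem of H.~Bass~\cite{Bass}, and torsions not represented by units were found by B.~Magurn, R.~Oliver and L.~Vaserstein~\cite{MOV}.
Statement (3) is due to P.~Pushkar and Yu.~Rudyak~\cite{PushRud}.
\end{proof}

Critical points forced by torsion are considered by V.~Sharko~\cite{Sha}, M.~Gromov~\cite{Gro}, and, in connection with Lagrangian intersections, by Y.~Eliashberg and M.~Gromov~\cite{EG}.
The basic question is whether torsion alone can force \emph{many} critical points.
We know of no earlier example with $\rk\tau>2$.
The lower bounds obtained recently for closed manifolds by G.~Avramidi and T.~Delzant~\cite{AD} and by F.~Manin, B.~Tshishiku and S.~Weinberger~\cite{MTW} start from non-zero homology or bordism classes, whereas the pair $(W,M_0)$ is acyclic for all coefficients.

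We will show that $\rk\tau$ and $\mu(W)$ can be arbitrarily large, and that the same holds for $\mu(N,\xi)$ when the Novikov homology of $\xi$ vanishes, see Theorems~\ref{th:rank}, \ref{th:hcob} and~\ref{th:circle}.

The idea is as follows.
For a group acting on a hyperbolic space with suitably large displacements, an invertible $m\times m$ matrix over the group algebra can be realized as a motion of representations of finite subgroups, whose total size is at all times bounded by $m$.
We construct a torsion for which any such motion has to sweep a front across a large triangulated sphere.
At some moment the front is long, and a long front needs large representations.

Several ingredients come from elsewhere.
Lemma~\ref{lm:reduced} is a weighted form of the Euclidean algorithm of Avramidi and Delzant~\cite{AD}, which extends that of C.~Hog-Angeloni~\cite{Hog}; the graph used in its proof and the bound $2^n$ for paths in it are theirs.
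The decomposition of isomorphisms into local moves is modelled on work of G.~Bergman~\cite{Ber}, and the map $\partial$ of \S\ref{sect:frames} is a version of the boundary map of F.~Waldhausen~\cite{Wal}.
Elements of order $2$ in $K_0$ of rational group algebras go back to P.~Kropholler and B.~Moselle~\cite{KM}, and G.~Lehner~\cite{Leh} used the quaternion group of order $16$ to produce rationally non-trivial classes in the reduced $K_0$ of an integral group ring.

\section{Algebraic preliminaries}

All modules are left modules.
For a ring $R$ denote by $K_1^m(R)\subset K_1(R)$ the image of $\GL_m(R)$.
It is a subgroup, it contains the classes of all units when $m\geq1$, and ring homomorphisms preserve it.
We will use the following two known results.

\begin{enumerate}[label={\rm(K\arabic*)}, leftmargin=*]
\item\label{K:graph} (\cite{Wal}).
Let $H$ be the fundamental group of a finite graph of finite groups with vertex groups $H_v$, and $D$ a division ring of characteristic $0$.
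Then $K_0(DH)$ is the quotient of $\bigoplus_vK_0(DH_v)$ obtained by identifying the two inductions of every module over every edge group.
\item\label{K:nov} (\cite[Main Theorem]{PR}).
For any ring $R$ the group $K_1(R[[t]])\oplus K_0(R)$ is a direct summand of $K_1(R((t)))$, a projective module $P$ corresponding to multiplication by $t$ on $P((t))$.
Hence there is a homomorphism $\mathrm{ev}:K_1(R((t)))\to K_1(R)$ which is evaluation at $t=0$ on $K_1(R[[t]])$ and vanishes on $K_0(R)$.
\end{enumerate}

\begin{lemma}\label{lm:laurent}
Suppose the kernel of every endomorphism of $R^m$ is a direct summand.
Then $\mathrm{ev}$ maps $K_1^m(R((t)))$ into $K_1^m(R)$.
\end{lemma}
\begin{proof}
Let $U$ be an automorphism of $R((t))^m$.
Multiplying by a power of $t$, we may assume that $U$ has no pole.
Suppose $U^{-1}$ has a pole of order $p>0$ with leading coefficient $U'$.
Then $U(0)U'=0$.
Let $e$ be a projection of $R^m$ onto $\ker U(0)$, so that $U(0)e=0$ and $(1-e)U'=0$.
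The automorphism $U_1=U(t^{-1}e+1-e)$ has no pole, its inverse $(te+1-e)U^{-1}$ has a pole of order less than $p$, and $\mathrm{ev}[U_1]=\mathrm{ev}[U]$.
After finitely many steps we reach an automorphism of $R[[t]]^m$.
\end{proof}

{\bf Quaternions.}
Put $\kk=\bZ[1/2]$.
Let $Q$ be the generalized quaternion group of order $16$, $z\in Q$ its central involution, and
\[
D=\bQ Q/(1+z).
\]
This is the algebra of Hamilton quaternions over $\bQ(\sqrt2)$, so it is a division ring.
A quadratic extension of the $2$-adic field $\bQ_2$ splits every quaternion algebra over $\bQ_2$, whence $D\otimes\bQ_2\cong M_2(\bQ_2(\sqrt2))$.
For any group $\pi$ we have ring homomorphisms $\bZ[Q\times\pi]\to D\pi\leftarrow\kk\pi$.

\begin{lemma}\label{lm:lift}
Let $w\in K_1(\kk\pi)$ satisfy $2w=0$.
Then its image $w_D\in K_1(D\pi)$ belongs to the image of $K_1(\bZ[Q\times\pi])$.
\end{lemma}
\begin{proof}
Put $G=Q\times\pi$ and $\Lambda=\kk Q/(1+z)$.
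Then $\kk G=\kk[G/\langle z\rangle]\times\Lambda\pi$.
Let $w'\in K_1(\kk G)$ be zero in the first factor and the image of $w$ in the second.
The map $\kk\pi\to(D\otimes\bQ_2)\pi=M_2(\bQ_2(\sqrt2)\pi)$ is the scalar embedding, so under Morita equivalence it sends $w$ to the image of $2w$.
Hence $w'$ vanishes in $K_1(\bQ_2G)$.

Represent $w'$ by a matrix $U$ over $\kk G$ of so large a size that it is a product of elementary matrices over $\bQ_2G$.
These factors involve finitely many non-zero coefficients from $\bQ_2$.
Approximating them by elements of the dense subring $\kk$, we get a product $E$ of elementary matrices over $\kk G$ such that all coefficients of $UE^{-1}$ and $EU^{-1}$ are $2$-adic integers.
They also lie in $\kk$, hence in $\bZ$.
So $UE^{-1}$ is invertible over $\bZ G$, and its class maps to $w_D$.
\end{proof}

\section{Groups $\pi$ and $H$}\label{sect:groups}

From now on fix $m\geq1$.

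{\bf A triangulated sphere.}
Subdivide each face of a regular octahedron into $l^2$ equilateral triangles.
Denote the resulting triangulation of $S^2$ by $\Delta$ and the set of its triangles by $T$.
All vertices have even degree, so the triangles can be coloured black and white with the two triangles at each edge coloured differently.

For $y\in\bF_2^T$ let $|y|$ be the number of non-zero coordinates, and $\mathrm{per}(y)$ the number of edges of $\Delta$ whose two triangles carry different values of $y$.
The octahedron is bi-Lipschitz equivalent to the round sphere, so the isoperimetric inequality gives
\begin{equation}\label{equ:isop}
\min\bigl(|y|,\,|T|-|y|\bigr)\leq c_0\,\mathrm{per}(y)^2
\end{equation}
with $c_0$ independent of $l$.
Put $\kappa=c_0(16m^2)^2$ and fix $l$ so that $|T|>2\kappa+1$.

Consider the elementary abelian $2$-group whose basis is the set of vertices of $\Delta$.
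For an edge $j=\{u,u'\}$ put $a_j=uu'$, and let $A$ be the subgroup generated by these pairwise distinct elements.
A triangle $v\in T$ determines the subgroup
\[
V_v=\{1\}\cup\{a_j\mid j\subset v\}\cong(\bZ/2)^2 .
\]
Each $a_j$ belongs to exactly two of the groups $V_v$.

{\bf Constants.}
Let $\delta>0$ be such that in every $\mathrm{CAT}(-1)$ space the Gromov products $(x|x')_c=\frac12(d(c,x)+d(c,x')-d(x,x'))$ satisfy
\begin{equation}\label{equ:hyp}
(x|x'')_c\geq\min\{(x|x')_c,\,(x'|x'')_c\}-\delta,
\end{equation}
see~\cite[III.H.1]{BH}.
Put
\begin{gather*}
n=m|A|,\qquad n'=2n|A|,\qquad \eta=2^{n+1}\delta,\qquad C_0=4\eta+8\delta+4,\\
C=(n+1)C_0,\qquad \rho=2C+2\eta+(n')^2(C+1).
\end{gather*}

\begin{lemma}\label{lm:surface}
There is a compact connected orientable hyperbolic surface $S$ of genus at least $2$ whose boundary is a single geodesic of length $2\ell>2\rho$ with a collar of width $\rho$, and in which every loop shorter than $\rho$ is null-homotopic.
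\end{lemma}
\begin{proof}
Take a one-holed hyperbolic torus whose boundary is so short that it has a collar of width $\rho$.
Free groups are residually finite $3$-groups, so there is a regular covering of degree $3^k>1$ without closed geodesics of length at most $2\rho$.
Its boundary components have equal lengths and disjoint collars of width $\rho$, and their number is odd.
Glue all but one of them in pairs by orientation reversing isometries.
The result $S$ has Euler characteristic $-3^k$, hence genus at least $2$.
A loop shorter than $\rho$ either misses the glued geodesics or stays in the collar of one of them.
In both cases it is null-homotopic.
\end{proof}

{\bf The complex $Y$.}
Let $Y^1$ be the graph with two vertices $o_+,o_-$ joined by edges $e(v,aV_v)$ of length $\ell$, one for each $v\in T$ and each coset $aV_v\in A/V_v$.
Divide $\partial S$ into two arcs of length $\ell$ by two points, also called $o_\pm$.
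For each edge $j$ of $\Delta$, with black triangle $v$ and white triangle $v'$, and each coset $a\langle a_j\rangle$, attach a copy of $S$ to $Y^1$ by identifying the first arc with $e(v,aV_v)$ and the second with $e(v',aV_{v'})$.
Denote the result by $Y$.
The group $A$ acts on $Y$ by isometries, fixing $o_\pm$ and permuting the edges and the copies of $S$.
Put
\[
\Gamma=\pi_1(Y,o_+),\qquad \pi=\Gamma\rtimes A,
\]
and let $q:\pi\to A$ be the projection.
Then $\pi$ acts properly and cocompactly on the universal covering $X$ of $Y$, and $q$ maps the stabilizer of a point of $X$ isomorphically onto the stabilizer of its image in $Y$.

\begin{lemma}\label{lm:displ}
The space $X$ is $\mathrm{CAT}(-1)$, and $d(x,gx)\geq\rho$ for all $x\in X$ and $1\neq g\in\Gamma$.
\end{lemma}
\begin{proof}
The link of a point of $Y^1$ in $Y$ is a graph whose edges have length $180^\circ$ and distinct ends.
So the link condition holds and $X$ is $\mathrm{CAT}(-1)$, see~\cite[II.4, II.5]{BH}.
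Take a loop in $Y$ shorter than $\rho$.
If it misses $Y^1$, it is null-homotopic in a copy of $S$.
Otherwise it stays in the union of the collars.
Orthogonal projection of the collars deforms it to a loop in $Y^1$ shorter than $\ell$, which is null-homotopic.
\end{proof}

{\bf The splitting of $\pi$.}
Choose an arc in $S$ which joins the midpoints of the two boundary arcs and cuts $S$ into surfaces $S_+\ni o_+$ and $S_-\ni o_-$ of positive genus.
Its copies form a two-sided $A$-invariant graph $\Theta$, which cuts $Y$ into parts $Y_+$ and $Y_-$.
The quotient $\Theta/A$ is the dual graph of $\Delta$, and $\Theta$ is connected since the $a_j$ generate $A$.

Collapsing the tree $Y^1\cap Y_\pm$ shows that $\pi_1Y_\pm$ is a free product of copies of $\pi_1S_\pm$, one for each edge of $\Theta$, and that this edge becomes the boundary loop in its own factor.
Hence $\pi_1\Theta\to\pi_1Y_\pm$ is injective, $\Gamma=\pi_1Y_+*_{\pi_1\Theta}\pi_1Y_-$, and the components of the preimage of $\Theta$ in $X$ are trees.
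We call them \emph{walls}.

Let $\Tree$ be the tree dual to the walls.
The group $\pi$ acts on $\Tree$ with one orbit of edges and two orbits of vertices.
Fix an edge $\varepsilon$ and let $H\subset\pi$ be its stabilizer.
The action of $H$ on the corresponding wall presents $H$ as the fundamental group of a graph of groups over the dual graph of $\Delta$.
The map $q$ identifies its vertex groups with the $V_v$ and its edge groups with the $\langle a_j\rangle$.

By~\ref{K:graph} every $x\in K_0(DH)$ can be written as $x=\sum_{v}\ind x_v$ with $x_v\in K_0(DV_v)$.
Modules induced from $\langle a_j\rangle$ to $V_v$ have even dimension, so~\ref{K:graph} also shows that
\[
y:K_0(DH)\to\bF_2^T,\qquad y(x)=(\dim_Dx_v \bmod 2)_{v\in T},
\]
is a well defined homomorphism.
Notice that $DA$ is a product of copies of $D$ indexed by the characters $\chi:A\to\{\pm1\}$, and similarly for subgroups of $A$.

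\begin{lemma}\label{lm:front}
Suppose every character has multiplicity between $-m$ and $m$ in $q_*x\in K_0(DA)$.
Then either $|y(x)|\leq\kappa$ or $|y(x)|\geq|T|-\kappa$.
\end{lemma}
\begin{proof}
Let $x_v(\psi)$ be the multiplicity of a character $\psi$ of $V_v$ in $x_v$.
The multiplicity of $\chi$ in $q_*x$ is $f(\chi)=\sum_vx_v(\chi|_{V_v})$.
Its Fourier coefficient at $a_j$ equals
\[
\hat f(a_j)=\frac1{|A|}\sum_\chi f(\chi)\chi(a_j)=\frac14\sum_{v\supset j}\sum_\psi x_v(\psi)\psi(a_j).
\]
So $4\hat f(a_j)$ is an odd integer whenever $y(x)$ takes different values on the two triangles at $j$.
By Parseval's identity $\sum_j\hat f(a_j)^2\leq m^2$.
Hence $\mathrm{per}(y(x))\leq16m^2$, and it remains to apply~\eqref{equ:isop}.
\end{proof}

\section{Main results}

Let $\pi$ be the group constructed in \S\ref{sect:groups} for the given $m\geq1$, and $G=Q\times\pi$.
By Lemma~\ref{lm:displ} the group $G$ is hyperbolic, and in particular finitely presented.

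\begin{theorem}[Torsions of large rank]\label{th:rank}
There exists $\tau\in\Wh(G)$ with $\rk\tau>m$.
\end{theorem}

\begin{theorem}[Functions on $h$-cobordisms]\label{th:hcob}
For every $d\geq5$ there is a smooth $d$-dimensional $h$-cobordism $W$ with $\pi_1W=G$ and with diffeomorphic ends such that $\mu(W)>2m$.
If $d\geq6$, then some finite covering of $W$ is a product.
\end{theorem}

\begin{theorem}[Maps to the circle]\label{th:circle}
For every $d\geq5$ there are a closed smooth $d$-manifold $N$ with $\pi_1N=G\times\bZ$ and a class $\xi$ of maps $N\to S^1$, inducing the projection onto $\bZ$, such that
\begin{enumerate}[label={\rm(\alph*)}]
\item the infinite cyclic covering of $N$ is homotopy equivalent to a closed $(d-1)$-manifold, and the Novikov homology groups of $N$ over $\bZ G((t))$ and $\bZ G((t^{-1}))$ vanish;
\item $\mu(N,\xi)>2m$.
\end{enumerate}
\end{theorem}

\begin{remark}
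The group $G$ depends on $m$.
The direct sum of these groups over all $m$ retracts onto each of them, so the rank is unbounded on the Whitehead group of a single countable group.
We do not know whether this can happen for a single finitely presented group.
\end{remark}

Put $R=D\pi$ and $\mathbf1=(1,\ldots,1)\in\bF_2^T$.
In \S\ref{sect:frames} we define a homomorphism $\partial:K_1(R)\to K_0(DH)$.
The following two propositions are proved in \S\ref{sect:small} and \S\ref{sect:class}.

\begin{proposition}\label{pr:small}
If $U\in\GL_m(R)$, then $|y(\partial[U])|\leq\kappa$.
In particular, $y(\partial[U])\neq\mathbf1$.
\end{proposition}

\begin{proposition}\label{pr:class}
There exists $w\in K_1(\kk\pi)$ such that $2w=0$ and $y(\partial w_D)=\mathbf1$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:rank}]
The two propositions give
\begin{equation}\label{equ:main}
w_D\notin K_1^m(R).
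\end{equation}
By Lemma~\ref{lm:lift} there is $\tilde\tau\in K_1(\bZ G)$ which maps to $w_D$, so $\tilde\tau\notin K_1^m(\bZ G)$.
This subgroup contains the classes of the units $\pm g$, $g\in G$.
Hence the image $\tau\in\Wh(G)$ of $\tilde\tau$ has rank greater than $m$.
\end{proof}

\section{Homomorphism $\partial:K_1(R)\to K_0(DH)$}\label{sect:frames}

\begin{definition}
A \emph{frame} of an $R$-module $F$ is a decomposition $F=\bigoplus_{i\in I}F_i$ into non-zero finite-dimensional $D$-subspaces which $\pi$ permutes with finitely many orbits and with finite stabilizers $\pi_i$.
A \emph{placement} of the frame is an equivariant map $p$ from $I$ to the set of vertices of $\Tree$.
\end{definition}

A module with a frame is a finite sum of modules $\ind_{\pi_i}^\pi F_i$.
By Maschke's theorem it is a summand of a finitely generated free module, with a complement which also has a frame.
Placements exist, since every finite subgroup of $\pi$ fixes a vertex of $\Tree$.

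Let $x_+$ be an end of $\varepsilon$, $\pi_+$ its stabilizer, and $\Tree^-$ the half of $\Tree$ separated from $x_+$ by $\varepsilon$.
For a placed frame $\Phi$ put
\[
F^-(\Phi)=\bigoplus_{p(i)\in\Tree^-}F_i .
\]
This is a projective $DH$-module.
A \emph{tail} of $\Phi$ is a submodule obtained from this sum by omitting finitely many $H$-orbits of summands.

\begin{lemma}
Let $\Phi,\Phi'$ be placed frames of $F$.
Then every tail of $\Phi$ contains a tail of $\Phi'$.
\end{lemma}
\begin{proof}
The pairs $(i',i)$ such that $F'_{i'}$ has non-zero projection to $F_i$ form finitely many $\pi$-orbits.
Fix such a pair, and suppose that $p'(gi')\in\Tree^-$ while $F_{gi}$ is not in the given tail.
Then either $g^{-1}\varepsilon$ separates $p'(i')$ from $p(i)$, or $gi$ lies in one of the omitted orbits.
Since $\pi_i$ is finite, this confines $g$ to finitely many cosets $Hg$.
\end{proof}

Thus any finitely many tails, of any placed frames, contain a common tail.
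Every tail is a direct summand of the $DH$-module $F$.
It follows that the quotient of a tail by a smaller one is projective, and by the lemma it is finitely generated.
Hence
\[
[\Phi:\Phi']=[F^-(\Phi)/L]-[F^-(\Phi')/L]\in K_0(DH)
\]
does not depend on the choice of a tail $L\subset F^-(\Phi)\cap F^-(\Phi')$.
This index is invariant under isomorphisms, additive under direct sums, and satisfies $[\Phi:\Phi'']=[\Phi:\Phi']+[\Phi':\Phi'']$.
Therefore, for an automorphism $\alpha$ of $F$, the class $[\alpha\Phi:\Phi]$ does not depend on $\Phi$ and is additive in $\alpha$.
We obtain a homomorphism
\[
\partial:K_1(R)\to K_0(DH),\qquad \partial[\alpha]=[\alpha\Phi:\Phi],
\]
and this formula holds for every module with a frame.

\begin{lemma}\label{lm:index}
\begin{enumerate}[label={\rm(\alph*)}, wide]
\item\label{index:move}
Suppose $\Phi'$ is obtained from $\Phi$ by moving $p(i)$ across $\varepsilon$ and changing $p$ equivariantly on the orbit of $i$, where $\pi_i\subset H$.
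Then $[\Phi:\Phi']=\pm[\ind_{\pi_i}^HF_i]$ and $|y([\Phi:\Phi'])|\leq1$.
\item\label{index:bound}
For any placed frames $\Phi,\Phi'$ of $F=R^m$, all multiplicities in $q_*[\Phi:\Phi']$ lie between $-m$ and $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{index:move}
The summand $F_{gi}$ changes sides exactly when $g\in H$.
The finite group $\pi_i$ is conjugate in $H$ into a vertex group, which gives the inequality.

\ref{index:bound}
Put $F^0(\Phi)=\bigoplus_{p(i)=x_+}F_i$.
The edges at $x_+$ correspond to $\pi_+/H$, so $F=F^0(\Phi)\oplus\ind_H^{\pi_+}F^-(\Phi)$, and likewise for $\Phi'$.
Dividing both decompositions by the $D\pi_+$-submodule generated by a common tail, we get
\[
\ind_H^{\pi_+}[\Phi:\Phi']=[F^0(\Phi')]-[F^0(\Phi)].
\]
The module $\ind_{\pi_+}^\pi F^0(\Phi)$ is a summand of $R^m$, so $q_*F^0(\Phi)$ is a summand of $(DA)^m$.
The same holds for $\Phi'$.
\end{proof}

\section{Simplification of bases}

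Let $Z$ be a $\Gamma$-set with an equivariant map $z\mapsto x_z\in X$ and invariant weights $h_z\geq0$.
Denote by $D^{(Z)}$ the $D\Gamma$-module of finitely supported functions $Z\to D$.
For $c\in X$ and $\zeta\in D^{(Z)}$ put
\[
d_z(c)=d(c,x_z)+h_z,\qquad |\zeta|_c=\max_{z\in\supp\zeta}d_z(c),\qquad |0|_c=-\infty .
\]

\begin{definition}
A \emph{reduced basis} of a $D\Gamma$-submodule $F\subset D^{(Z)}$ is a $D$-basis $\BB$, freely permuted by $\Gamma$ with at most $n$ orbits, together with an equivariant choice of \emph{centres} $c_b\in X$, $b\in\BB$, such that the \emph{radii} $r_b=|b|_{c_b}$ satisfy
\begin{equation}\label{equ:reduced}
d(c,c_b)+r_b\leq|\zeta|_c+C
\end{equation}
whenever $c\in X$ and $b$ occurs in the expansion of $\zeta\in F$.
\end{definition}

\begin{lemma}[cf.~\cite{AD}]\label{lm:reduced}
Every $D\Gamma$-submodule $F\subset D^{(Z)}$ with at most $n$ generators has a reduced basis.
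\end{lemma}
\begin{proof}
Among generating sets of the least possible size, with a centre chosen for each generator, take one for which the sum of the radii is within $1$ of its infimum.
Let $\BB$ be the family of all $\Gamma$-translates of the generators, with translated centres.
We will prove~\eqref{equ:reduced} for every finite combination $\zeta=\sum_{b\in J}\alpha_bb$ with non-zero coefficients and every $b\in J$.
Since $|0|_c=-\infty$, this also proves that $\BB$ is linearly independent.

Fix $c$ and put $b^\pm=d(c,c_b)\pm r_b$.
All Gromov products are taken at $c$.
For $z\in\supp b$ we have $d_z(c_b)\leq r_b$, whence
\begin{equation}\label{equ:prod}
d_z(c)\leq b^+,\qquad (c_b|x_z)=\tfrac12\bigl(d(c,c_b)+d_z(c)-d_z(c_b)\bigr)\geq\tfrac12\bigl(b^-+d_z(c)\bigr).
\end{equation}
Let $\sigma_0=\max_Jb^+$ be attained at $b_0$, and suppose, on the contrary, that $|\zeta|_c<\sigma_0-C$.

For $\sigma\in[\sigma_0-C,\sigma_0)$ consider the graph whose vertices are the $b\in J$ with $b^+>\sigma$, two of them being adjacent if their supports share a point $z$ with $d_z(c)>\sigma$.
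Let $J_\sigma$ be the component of $b_0$.
It grows as $\sigma$ decreases.
All $b\in J$ whose supports contain a given $z$ with $d_z(c)>\sigma$ lie in one component, and $\zeta(z)=0$.
Therefore
\begin{equation}\label{equ:cancel}
\zeta_\sigma=\sum_{b\in J_\sigma}\alpha_bb\quad\text{satisfies}\quad|\zeta_\sigma|_c\leq\sigma .
\end{equation}

1) If $b$ and $b'$ are joined by a path with at most $2^n$ edges whose vertices $b''$ all satisfy $(b'')^-\geq\lambda$, then \eqref{equ:hyp} and \eqref{equ:prod} give
\begin{equation}\label{equ:path}
(c_b|c_{b'})\geq\tfrac12(\lambda+\sigma)-\eta .
\end{equation}
Suppose in addition that $b,b'$ lie in one orbit, of radius $r$, and that $\lambda=\sigma-2r$.
Both centres are within $\sigma_0-r$ of $c$, so
\[
d(c_b,c_{b'})\leq2(\sigma_0-r)-2(\sigma-r-\eta)\leq2C+2\eta<\rho .
\]
By Lemma~\ref{lm:displ}, in this case $b=b'$.

2) Number the orbits in order of non-decreasing radius.
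We claim that \emph{a simple path using only the first $k$ orbits has fewer than $2^k$ vertices}.
This is clear for $k=0$.
Let $r$ be the radius of the $k$-th orbit, so that $b^-=b^+-2r_b>\sigma-2r$ along the path.
By induction, two successive vertices from the $k$-th orbit would be at most $2^{k-1}$ edges apart, which is impossible by 1).
So there is at most one such vertex, and the claim follows by induction.

Thus any two vertices of $J_\sigma$ are joined by a path with fewer than $2^n$ edges.
By 1) again, \emph{a vertex minimizing $b^-$ on $J_\sigma$ is the only member of its orbit in $J_\sigma$}.

3) For $k=1,\ldots,n+1$ put $\sigma_k=\sigma_0-kC_0$ and let $b_k$ minimize $b^-$ on $J_{\sigma_k}$.
If $b_k^+<\sigma_{k-1}$ for all $k$, then the $b_k$ are distinct.
Two of them lie in one orbit, which contradicts 2) for the larger of the two indices.
Hence there are $\sigma$ and a minimizer $b_*\in J_\sigma$ with $b_*^+\geq\sigma+C_0$.
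Put $\lambda=b_*^-$.
Then
\[
r_{b_*}\geq\tfrac12(\sigma-\lambda)+\tfrac12C_0 .
\]
By 2) we may replace the generator in the orbit of $b_*$ with $\zeta_\sigma$ and still have a generating set.
In particular, $\zeta_\sigma\neq0$ by minimality of the number of generators.

4) It remains to find a centre $c'$ for $\zeta_\sigma$.
Put $s=\frac12(\lambda+\sigma)$.
If $s\leq0$, take $c'=c$; then $|\zeta_\sigma|_{c'}\leq\sigma\leq\frac12(\sigma-\lambda)$.
Otherwise $0<s<d(c,c_{b_*})$, and we take the point $c'$ of the segment $[c,c_{b_*}]$ at distance $s$ from $c$.
Let $z\in\supp\zeta_\sigma$, so $z\in\supp b$ for some $b\in J_\sigma$.
By~\eqref{equ:cancel} we have $\frac12(\lambda+d_z(c))\leq s$.
Applying \eqref{equ:hyp}, \eqref{equ:path} and \eqref{equ:prod} to the chain $c',c_{b_*},c_b,x_z$, we get $(c'|x_z)\geq\frac12(\lambda+d_z(c))-\eta-2\delta$.
Hence
\[
d_z(c')=s+d_z(c)-2(c'|x_z)\leq\tfrac12(\sigma-\lambda)+2\eta+4\delta .
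\]
In both cases $|\zeta_\sigma|_{c'}\leq r_{b_*}-2$, which contradicts the choice of the generators.
\end{proof}

\begin{corollary}\label{cor:summand}
The kernel of every endomorphism of $R^m$ is a direct summand.
\end{corollary}
\begin{proof}
Write $R^m=D^{(Z)}$ with $Z=\pi\times\{1,\ldots,m\}$, $x_{(g,k)}=go$ for a fixed $o\in X$, and zero weights.
The image of an endomorphism has at most $n$ generators over $D\Gamma$, so it is $D\Gamma$-free by Lemma~\ref{lm:reduced}.
As $[\pi:\Gamma]$ is invertible in $D$, the image is projective over $R$.
\end{proof}

\section{Proof of Proposition~\ref{pr:small}}\label{sect:small}

Say that two placed frames of $F=R^m$ are \emph{connected} if they are the ends of a finite sequence of placed frames in which consecutive terms satisfy $|y([\Phi:\Phi'])|\leq1$.

The fixed set of $\pi_i$ in $\Tree$ is a subtree, so by Lemma~\ref{lm:index}\ref{index:move} any two placements of the same frame are connected.
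Hence we may speak of connected frames without naming placements.
A frame is connected to each of its refinements, since a placement passes to the refinement without changing $F^-$.

A \emph{layered frame} is a finite filtration of $F$ by $R$-submodules with a frame on each successive quotient.
The quotients are projective, so the filtration splits, and each splitting yields a frame of $F$, called a \emph{lift}.
Two lifts differ by a block unitriangular automorphism, whose class in $K_1(R)$ is zero.
So any two lifts are connected.

\begin{lemma}\label{lm:connected}
Let $\{e_k\}$ and $\{e'_k\}$ be two $R$-bases of $F$.
Then the frames formed by the lines $Dge_k$ and by the lines $Dge'_k$, $g\in\pi$, are connected.
\end{lemma}
\begin{proof}
1) \emph{A family of norms.}
Let $Z$ consist of two copies of $\pi\times\{1,\ldots,m\}$, with $x_{(g,k)}=go$.
Embed $F$ into $D^{(Z)}$ by taking coordinates in both bases.
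For $s\in\bZ$ give the first copy the weight $\max(s,0)$ and the second the weight $\max(-s,0)$.
The resulting norms $|\zeta|^s_c$ satisfy $|g\zeta|^s_{gc}=|\zeta|^s_c$ for all $g\in\pi$, and they change by at most $1$ when $s$ changes by $1$.

Let $\BB_s$ be a reduced basis for the $s$-th norm.
Each of the two $R$-bases is a finite combination of translates of the other.
So for $s_0$ large the $s_0$-th norm is always attained on the first copy, and we may take $\BB_{s_0}=\{ge_k\}$ with centres $go$ and radii $s_0$.
Similarly we take $\BB_{-s_0}=\{ge'_k\}$.

As $\Gamma$ is normal in $\pi$, the $\pi$-translates of $\BB_s$ form a collection $\CC_s$ of at most $|A|$ reduced bases.
Let $\CC$ be either $\CC_s$ or $\CC_s\sqcup\CC_{s+1}$.
The disjoint union of its bases has at most $n'$ orbits of $\Gamma$.
If $b$ belongs to one of these bases and $b'$ occurs in its expansion in another, then~\eqref{equ:reduced} with $\zeta=b$ and $c=c_b$ gives
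\begin{equation}\label{equ:close}
d(c_b,c_{b'})+r_{b'}\leq r_b+C+1 .
\end{equation}

2) \emph{The layered frame of $\CC$.}
Call $r\in\bR$ a \emph{gap} if no radius occurring in $\CC$ lies in $(r,r+C+1]$.
By~\eqref{equ:close}, for a gap $r$ the span of the elements of radius at most $r$ is the same for all bases from $\CC$.
So it is an $R$-submodule, and these submodules form a finite filtration of $F$.

Consider the basis elements belonging to one quotient of this filtration.
Successive values of their radii differ by at most $C+1$, so any two differ by at most $(n'-1)(C+1)$.
Join two of these elements if one occurs in the expansion of the other.
By~\eqref{equ:close} their centres are then within $n'(C+1)$ of each other.

No component of this graph contains two elements of one $\Gamma$-orbit.
Indeed, the shortest path between two such elements would have at most $n'$ edges, so their centres would be within $(n')^2(C+1)<\rho$.
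Hence the components are finite, and their stabilizers in $\pi$ meet $\Gamma$ trivially and are finite.
The elements of a component taken from any one basis span the same subspace of the quotient.
These subspaces form a frame of the quotient.
We have thus obtained a layered frame $\Lambda(\CC)$.

3) \emph{Comparison.}
Let $\CC=\CC_s\sqcup\CC_{s+1}$.
A gap for $\CC$ is a gap for $\CC_s$, and each component for $\CC_s$ lies in a component for $\CC$.
In both layered frames, all terms of the filtration and all summands are spanned by subsets of $\BB_s$.
Therefore the filtration of $\Lambda(\CC_s)$ induces on each summand of $\Lambda(\CC)$ a filtration whose quotients are sums of summands of $\Lambda(\CC_s)$.

By Maschke's theorem this filtration has a splitting invariant under the finite stabilizer of the summand.
Choose one in each $\pi$-orbit of summands and translate it.
We see that a lift of $\Lambda(\CC)$ has a refinement which is a lift of $\Lambda(\CC_s)$.
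The same holds for $\CC_{s+1}$, so the lifts of $\Lambda(\CC_s)$ and $\Lambda(\CC_{s+1})$ are connected.
Finally, $\Lambda(\CC_{s_0})$ and $\Lambda(\CC_{-s_0})$ are the two given frames.
\end{proof}

Now let $\Phi_0$ be the frame of lines of the standard basis, with any placement, and let $U\in\GL_m(R)$.
By Lemma~\ref{lm:connected} there is a sequence $\Phi_0,\Phi_1,\ldots,\Phi_k=U\Phi_0$ along which the number $|y([\Phi_i:\Phi_0])|$ changes by at most $1$ at each step.
This number starts at $0$.
By Lemmas~\ref{lm:index}\ref{index:bound} and~\ref{lm:front} it is always either at most $\kappa$ or at least $|T|-\kappa>\kappa+1$.
Hence it never exceeds $\kappa$, and $|y(\partial[U])|\leq\kappa$.
\qed

\section{Proof of Proposition~\ref{pr:class}}\label{sect:class}

{\bf A relation between representations of $A$.}
Let $I_v$ be the augmentation ideal of $\kk V_v$, i.e.\ the sum of the three non-trivial characters of $V_v$, and let $s_j$ be the non-trivial character of $\langle a_j\rangle$ over $\kk$.
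A non-trivial character $\psi$ of $V_v$ satisfies $\psi(a_j)=-1$ for exactly two edges $j$ of $v$.
So an ordering of these two edges, chosen for each pair $(v,\psi)$, gives isomorphisms of $\kk V_v$-modules
\[
\varphi_v:\bigoplus_{j\subset v}\ind_{\langle a_j\rangle}^{V_v}s_j\longrightarrow I_v\oplus I_v .
\]
Put
\[
P=\bigoplus_j\ind_{\langle a_j\rangle}^As_j,\qquad
E_\bullet=\bigoplus_{v\ \mathrm{black}}\ind_{V_v}^AI_v,\qquad
E_\circ=\bigoplus_{v\ \mathrm{white}}\ind_{V_v}^AI_v .
\]
Every edge lies in one black and one white triangle, so the $\varphi_v$ induce isomorphisms $\varphi_\bullet:P\to E_\bullet^2$ and $\varphi_\circ:P\to E_\circ^2$.

A character $\chi$ of $A$ is given by a function $x$ from the vertices of $\Delta$ to $\{0,1\}$, defined up to $x\mapsto1-x$.
Call an edge or a triangle \emph{mixed} if $x$ is not constant on it.
The $\chi$-isotypic parts of $P$, $E_\bullet$ and $E_\circ$ have bases indexed by the mixed edges, the mixed black triangles and the mixed white triangles respectively.
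For each $\chi$ choose a bijection between the last two sets.
This defines an isomorphism $\beta:E_\bullet\to E_\circ$.

\begin{lemma}\label{lm:sign}
The orderings can be chosen so that the automorphism $(\beta\oplus\beta)^{-1}\varphi_\circ\varphi_\bullet^{-1}$ has zero class in $K_1(\kk A)$.
\end{lemma}
\begin{proof}
On the $\chi$-isotypic part this automorphism permutes the basis.
Let $(-1)^{\nu(\chi)}$ be the sign of the permutation; it does not depend on the chosen bijections.
Since $\kk A$ is a product of copies of $\kk$, we need $\nu\equiv0$ modulo $2$.
Reversing the ordering at $(v,\psi)$ changes $\nu(\chi)$ exactly when $\chi|_{V_v}=\psi$.
So it suffices to show that, for some orderings, $\nu$ is a sum of functions each of which depends on one restriction $\chi|_{V_v}$ and vanishes when that restriction is trivial.

Orient $S^2$ and order each pair of edges counterclockwise around their common vertex.
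Extend $x$ linearly over the triangles.
The oriented boundary of the region $\{x\geq\frac12\}$ consists of, say, $k$ circles, which pass alternately through black and white mixed triangles.
If all pairs were ordered along these circles, each circle would contribute a cycle of even length, that is, the sign $-1$.
Our ordering differs from that one exactly in the triangles having two vertices with $x=1$.

Let $t_i$ be the number of triangles having exactly $i$ vertices with $x=1$, and let $n_0$ and $n_1$ be the numbers of vertices and edges on which $x\equiv1$.
Then $\nu\equiv k+t_2$.
The number $k$ has the parity of the Euler characteristic $n_0-n_1+t_3$ of the region, and $2n_1=t_2+3t_3$.
Hence $\nu\equiv n_0+n_1$.

The number $N_\bullet$ of mixed black triangles is half the number of mixed edges, so $N_\bullet=\frac12\sum_u\deg(u)x(u)-n_1$.
All degrees are even, and therefore $\nu+N_\bullet$ is an $\bF_2$-linear function of $x$.
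It vanishes at $x\equiv1$, which gives the trivial character.
So it is a sum of functions $x(u)+x(u')$ for some edges $\{u,u'\}$.
These functions are of the required kind, and $N_\bullet$ is a sum of functions of the required kind.
\end{proof}

{\bf Transport along fixed paths.}
Let $B\subset A$ be a subgroup and $L$ a $\kk B$-module.
For a point $\tilde o\in X$ lying over the fixed set $Y^B$, identify $B$ with a subgroup of the stabilizer of $\tilde o$ by means of $q$, and put $L[\tilde o]=\kk\pi\otimes_{\kk B}L$.
For $g\in\Gamma$ the formula $r\otimes\lambda\mapsto rg\otimes\lambda$ identifies $L[g\tilde o]$ with $L[\tilde o]$.
The copy of $B$ in $\pi$ does not change along a lift of a path in $Y^B$.
So the modules $L[\,\cdot\,]$ form a local system of $\kk\pi$-modules on $Y^B$.
Its transport maps are natural in $L$ and compatible with induction of $L$ to a larger subgroup fixing the path.

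The edge $\gamma_v=e(v,V_v)$ goes from $o_+$ to $o_-$ and is fixed by $V_v$.
Transport of the modules $I_v$ along the edges $\gamma_v$ gives isomorphisms
\[
\theta_\bullet:E_\bullet[o_+]\to E_\bullet[o_-],\qquad\theta_\circ:E_\circ[o_+]\to E_\circ[o_-].
\]
Maps of $A$-modules induce maps at both points $o_\pm$, which we denote by the same letters.
Define
\[
\omega=\theta_\bullet^{-1}\beta^{-1}\theta_\circ\,\beta\in\mathrm{Aut}\,E_\bullet[o_+],\qquad w=[\omega]\in K_1(\kk\pi).
\]

{\bf Proof that $2w=0$.}
By Lemma~\ref{lm:sign} the class $2w=[\omega\oplus\omega]$ does not change if both occurrences of $\beta\oplus\beta$ are replaced with $\varphi_\circ\varphi_\bullet^{-1}$.
Conjugating the result by $\varphi_\bullet$, we obtain the automorphism
\[
\bigl(\varphi_\bullet^{-1}(\theta_\bullet\oplus\theta_\bullet)\varphi_\bullet\bigr)^{-1}\circ\bigl(\varphi_\circ^{-1}(\theta_\circ\oplus\theta_\circ)\varphi_\circ\bigr)
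\]
of $P[o_+]=\bigoplus_js_j[o_+]$.
Let $v$ and $v'$ be the black and the white triangle at $j$.
By naturality, this automorphism acts on $s_j[o_+]$ as transport along $\gamma_{v'}$ and back along $\gamma_v$.
That loop bounds a copy of $S$ fixed by $a_j$, so it is a product of commutators in $\pi_1(Y^{\langle a_j\rangle},o_+)$.
Hence $2w=0$.

{\bf Proof that $y(\partial w_D)=\mathbf1$.}
Extend scalars to $D$.
For a point $\tilde o$ over $o_\pm$, the module $I_v[\tilde o]$ has the frame $\{g\otimes I_v\}$.
Place $g\otimes I_v$ at the vertex of $\Tree$ whose region of $X$ contains $g\tilde o$.
This gives placed frames of the four modules $E_\bullet[o_\pm]$ and $E_\circ[o_\pm]$.

The map $\beta$ is induced from the stabilizer of $\tilde o$, so it preserves the submodules $F^-$ and contributes nothing to the index.
To compute the transport along $\gamma_v$, use a lift of $\gamma_v$ which crosses the wall of $\varepsilon$.
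The transport is then the identity of $\ind_{V_v}^\pi I_v$, while the placement moves across $\varepsilon$.
By Lemma~\ref{lm:index}\ref{index:move},
\[
\partial w_D=\sum_{v\in T}\pm\bigl[\ind_{V_v}^H(D\otimes I_v)\bigr].
\]
Each $D\otimes I_v$ has dimension $3$, whence $y(\partial w_D)=\mathbf1$.
\qed

\section{Proof of Theorems~\ref{th:hcob} and~\ref{th:circle}}

Let $\tilde\tau\in K_1(\bZ G)$ and $\tau\in\Wh(G)$ be as in the proof of Theorem~\ref{th:rank}.
Recall that the torsion of a based acyclic complex $C_*$ is the class of the matrix of an isomorphism $C_{\mathrm{odd}}\to C_{\mathrm{even}}$.
So it belongs to $K_1^m$ whenever $C_*$ has at most $2m$ basis elements.
Sign conventions for torsion play no role, because $K_1^m$ is a subgroup.

{\bf Construction of $W$} (cf.~\cite{Sta}).
Represent $\tilde\tau$ by a $k\times k$ matrix.
Let $K$ be the wedge of a finite $2$-complex $K_0$ with $\pi_1K_0=G$ and of $k$ copies of $S^2$.
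Let $h:K\to K$ be the identity on $K_0$ and map the spheres according to the matrix.
Then $h$ is a homotopy equivalence with torsion $\tau$ which induces the identity of $G$.

Embed $K$ into $\bR^d$, $d\geq5$, with a smooth regular neighbourhood $B$.
Since $B$ is parallelizable and has non-empty boundary, immersion theory~\cite{EM} gives an immersion $B\to\mathrm{Int}\,B$ in the homotopy class of $h$.
As $d>2\dim K$, we may assume that it is injective on $K$, hence near $K$.
Shrinking $B$ towards $K$, we obtain an embedding $\iota:B\to\mathrm{Int}\,B$ in the same class.
Put
\[
W=B\setminus\iota(\mathrm{Int}\,B),\qquad M_0=\iota(\partial B),\qquad M_1=\partial B.
\]
The complex $K$ has codimension at least $3$, so the inclusions of $M_0$, $M_1$ and $W$ into $B$ induce isomorphisms of fundamental groups.
By excision, $M_0\subset W$ is a homotopy equivalence with torsion $\tau$.
By Poincar\'e duality, $M_1\subset W$ is a homotopy equivalence as well.

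{\bf Proof of Theorem~\ref{th:hcob}.}
A Morse function on $W$ gives a based acyclic complex over $\bZ G$ with torsion $\tau$ and one basis element for each critical point~\cite{Mil}.
As $\rk\tau>m$, there are more than $2m$ critical points.

The subgroup $\Gamma\subset G$ has finite index and is an amalgamated product of free groups, so $\Wh(\Gamma)=0$ by~\cite{Wal}.
For $d\geq6$ the corresponding covering of $W$ is a product by the $s$-cobordism theorem.
\qed

{\bf Proof of Theorem~\ref{th:circle}.}
Let $N$ be obtained from $W$ by gluing $M_1$ to $M_0$ by means of $\iota$, and let $\xi$ be the class dual to the glued hypersurface.
Since $\iota$ induces the identity of $G$, we have $\pi_1N=G\times\bZ$.
The infinite cyclic covering is a chain of copies of $W$, so it is homotopy equivalent to $M=\partial B$.

Let $i_0,i_1:C_*(\widetilde M)\to C_*(\widetilde W)$ be the chain equivalences given by the two ends of $W$.
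The cellular complex of the universal covering of $N$ is simply equivalent to the mapping cone of $i_0-ti_1$ over $\bZ G[t^{\pm1}]$.
Modulo $t$ this map is $i_0$.
So its cone is acyclic over $\bZ G[[t]]$, and the torsion of the cone evaluates at $t=0$ to $\tilde\tau$, up to the class of a unit $\pm g$.
In the same way the cone is acyclic over $\bZ G((t^{-1}))$.
This proves (a).

Let $f$ be a Morse map in the class $\xi$.
By the theorem of A.~Pajitnov~\cite{Paj}, see also F.~Latour~\cite{Lat}, applied to $f$ or $-f$, there is a based free complex over $\bZ G((t))$ with one basis element for each critical point of $f$, together with a chain equivalence to $\bZ G((t))\otimes C_*(\widetilde N)$ whose torsion lies in the subgroup generated by $\pm G$, by $t$, and by the units from $1+t\,\bZ G[[t]]$.

Suppose $f$ has at most $2m$ critical points.
Then the torsion of $\bZ G((t))\otimes C_*(\widetilde N)$ belongs to $K_1^m(\bZ G((t)))$.
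Map it to $K_1(R((t)))$ and apply $\mathrm{ev}$.
By Corollary~\ref{cor:summand} and Lemma~\ref{lm:laurent} we get $w_D\in K_1^m(R)$, which contradicts~\eqref{equ:main}.
This proves (b).
\qed

\end{document}
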